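\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}

\def\RR{\mathbb{R}}
\def\CC{\mathbb{C}}
\def\ZZ{\mathbb{Z}}
\def\JJ{\mathbf{J}}
\def\KK{\mathbf{K}}
\def\Sm{\mathcal{S}}
\def\E{\mathcal{E}}
\def\Top{\mathrm{Top}}
\def\id{\mathrm{id}}
\def\d{\mathrm{d}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\centerline{\large\bf Topological Symplectic Manifolds and Smooth Structures}
\medskip
\centerline{Claude. Autonomous unpublished manuscript}
\bigskip

\begin{abstract}
A topological symplectic manifold is one whose changes of coordinates are, locally, uniform limits of symplectic embeddings. We show that in every even dimension at least 66 there is a closed topological symplectic manifold which has no smooth structure, and so is not homeomorphic to any symplectic manifold. We also show that in every even dimension at least 32 there are closed symplectic manifolds which are related by a symplectic homeomorphism but are not diffeomorphic. Both results come from one local model, obtained by changing the deck transformations of a Hamiltonian cover while keeping its holonomy.
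\end{abstract}

\section*{Introduction}

By a theorem of Eliashberg and Gromov, a diffeomorphism which is a uniform limit of symplectic maps is itself symplectic. One can therefore speak of symplectic homeomorphisms, and of topological (or $C^0$) symplectic manifolds, which are glued from open subsets of $\RR^{2n}$ by such maps; see \cite{BO,HLS} and \cite[Chapter 14]{MS}. Two questions come with the definition. Must a closed topological symplectic manifold carry a symplectic form? Must two closed symplectic manifolds related by a symplectic homeomorphism be symplectomorphic? Earlier work has found structure that survives in the limit, such as coisotropic submanifolds \cite{HLS} and a canonical bi-Lipschitz structure \cite{CZ}, but we know of no example that answers either question. The aim of this paper is to answer both in the negative. Our examples have high dimension, and they say nothing about the well known special case of whether $S^4$ is a topological symplectic manifold.

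Our construction resembles the approach of Montaldi and Ortega \cite{MO} to symplectic actions with no momentum map. They pass to a cover on which the cylinder valued momentum map lifts to an ordinary one, work there, and descend using the fact that deck transformations shift the momentum by the Hamiltonian holonomy. Here we descend along a different deck transformation with the same holonomy. The real valued momentum map then serves as the time in an Alexander trick, which conjugates the old deck transformation to the new one by a homeomorphism. Most of the work goes into finding a deck transformation for which this changes the smooth structure.

Section \ref{sec:smoothing} recalls the invariant that measures such a change, and proves that a certain 7-primary class is non-zero. This class is a product in the sense of Bredon \cite{Bredon}, taken with finite coefficients. The use of periodicity in the homotopy groups of $\Top(n)/O(n)$ to produce families of diffeomorphisms of a fixed disc follows Crowley, Schick and Steimle \cite{CSS}, who work at the prime 2.

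In Section \ref{sec:lifting} we realize this class by a family of compactly supported symplectomorphisms of the standard $\RR^{24}$. We lift diffeomorphisms to a cosphere bundle and embed the bundle in Euclidean space with a twisted framing. The closest earlier constructions are those of Dimitroglou Rizell and Evans \cite{DE}, who use cotangent lifts of exotic diffeomorphisms in $T^*S^n$, and of Casals, Keating and Smith \cite{CKS}, who find a smoothly non-trivial symplectomorphism of a disc with a non-standard symplectic form. The passage from loops of contactomorphisms to symplectomorphisms is taken from \cite{CKS}.

Section \ref{sec:twisting} uses the family to twist a Hamiltonian cover, and gives the local model. In Section \ref{sec:closed} we place this model in closed manifolds. Theorem \ref{thm:unique} gives symplectic homeomorphisms between non-diffeomorphic closed manifolds in all even dimensions from 32. The main result, Theorem \ref{thm:exist}, gives closed topological symplectic manifolds with no smooth structure in all even dimensions from 66. It also uses Liouville domains with disconnected boundary \cite{MNW} and symplectic caps \cite{CE,Laz}.

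\section{Smoothing classes of homeomorphisms}\label{sec:smoothing}

\subsection{The smoothing class}\label{sec:class}

We first collect what is needed from smoothing theory; the reference is \cite[Essays IV and V]{KS}. For a pointed finite complex $X$ put $\Sm(X)=[X,\Top/O]$. An element is a stable vector bundle together with a stable trivialization of the underlying topological bundle. Whitney sum makes $\Sm$ the degree zero part of a cohomology theory. We write $X_+$ for $X$ with a disjoint base point, and $Q^+$ for the one-point compactification of $Q$. Two vector bundle structures on one stable topological bundle over $X$ differ by an element of $\Sm(X_+)$.

A homeomorphism $h:Q\to Q'$ of smooth manifolds identifies their tangent microbundles, and so trivializes $h^*TQ'-TQ$ topologically. This defines the \emph{smoothing class} $\kappa(h)$. It is defined relative to any closed set near which $h$ is a diffeomorphism. In particular $\kappa(h)\in\Sm(Q^+)$ if $h$ is a diffeomorphism outside a compact set. The following properties hold, in both the absolute and the relative setting.
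\begin{description}
\item[(S1)] The class vanishes for diffeomorphisms, and $\kappa(h'h)=\kappa(h)+h^*\kappa(h')$. Concordant homeomorphisms, and in particular isotopic ones, have the same class.
\item[(S2)] The class is compatible with restriction to open sets. Extending $h$ by a diffeomorphism pulls $\kappa(h)$ back along the collapse map, and $\kappa(h\times\id)$ is the pullback of $\kappa(h)$ along the projection.
\item[(S3)] Let $\theta:\E\to\E'$ be a fibrewise homeomorphism of smooth vector bundles which covers $h$ and preserves the zero sections. Then $\kappa(\theta)$ is the pullback to $\E$ of $\kappa(h)+[h^*\E'-\E,\theta]$.
\end{description}
The last property is the splitting of the tangent microbundle of $\E$ along its zero section.

Let $H$ be the product of a closed manifold and a Euclidean space. A \emph{family} of diffeomorphisms of $\RR^d$ over $H$ will mean a compactly supported diffeomorphism $(w,z)\mapsto(w,f_w(z))$ of $H\times\RR^d$. The Alexander trick is the rescaling
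\begin{equation}\label{eq:alexander}
f^c_w(z)=c\,f_w(z/c)\quad(c>0),\qquad f^0_w=\id .
\end{equation}
If $\rho(t)$ rises from $0$ to $1$ over a bounded interval, the \emph{trace} $(w,t,z)\mapsto(w,t,f_w^{\rho(t)}(z))$ is a homeomorphism of $H\times\RR\times\RR^d$, and a diffeomorphism outside a compact set. Denote its class by
$$\kappa(f)\in\Sm(H^+\wedge S^{1+d}).$$
Any other compactly supported fibrewise topological isotopy from the identity to $f$ gives the same class, because (\ref{eq:alexander}) contracts the group of compactly supported homeomorphisms. Hence $\kappa(f)$ is unchanged by a smooth homotopy of families.

Using only the tangent spaces of $\RR^d$, one obtains an \emph{unstable class} $H^+\wedge S^{1+d}\to\Top(d)/O(d)$, which stabilizes to $\kappa(f)$. For $d\geq5$, Morlet's theorem says that every homotopy class of such maps comes from a family \cite{BL,KS}. Also, for $d\geq 5$ the map $\Top(d)/O(d)\to\Top/O$ is $(d+1)$-connected \cite[Essay V, \S5]{KS}.

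For $i\geq5$, $\pi_i(\Top/O)$ is the group of homotopy $i$-spheres. By \cite{KM} it is $\ZZ/28$ for $i=7$. For $25\leq i\leq33$ its 7-primary part is $\ZZ/7$ if $i=31$ and is zero otherwise. So if the cells of $X$ other than the base point have dimensions between 25 and 32, there is a natural isomorphism
\begin{equation}\label{eq:H31}
\Sm(X)_{(7)}\cong H^{31}(X;\ZZ/7).
\end{equation}

\subsection{A class on a Moore space}

Write $P^n=S^{n-1}\cup_7e^n$, so that $P^n\wedge S^k=P^{n+k}$.

\begin{proposition}\label{prop:x}
There is a map $x:P^{20}\to\Top(11)/O(11)$ whose class in $\Sm(P^{20})$ has non-zero underlying stable vector bundle.
\end{proposition}

\begin{proof}
The stable stems $\pi_7^s$ and $\pi^s_8$ have no 7-torsion, so $\pi_8(B\Top)_{(7)}=\pi_8(G/\Top)_{(7)}=\ZZ_{(7)}$. The cokernel of $\pi_8(BO)\to\pi_8(B\Top)$ is $\pi_7(\Top/O)=\ZZ/28$. Thus the generator of $\pi_8(BO)$ becomes divisible by 7 in $\pi_8(B\Top)$. Its pullback along the pinch map $P^8\to S^8$ generates $\widetilde{KO}(P^8)=\ZZ/7$ and is topologically trivial. It therefore comes from a map $P^8\to\Top/O$, which lifts to $\Top(11)/O(11)$. Compose this with the Adams map $P^{20}\to P^8$, which induces an isomorphism in $K$-theory \cite{Adams} and exists in these dimensions by \cite{CN}.
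\end{proof}

We also write $x$ for the stable class.

\begin{proposition}\label{prop:product}
Suppose the stable class of $\nu:S^{23}\to S^{12}$ has order divisible by $7$. Then the composite
$$P^{31}=P^8\wedge S^{23}\stackrel{1\wedge\nu}{\longrightarrow}P^8\wedge S^{12}=P^{20}\stackrel{x}{\longrightarrow}\Top/O$$
is not null-homotopic.
\end{proposition}

\begin{proof}
Let $C_\nu$ be the mapping cone of $\nu$, and put $C=S^8\wedge C_\nu=S^{20}\cup e^{32}$. Write a reduced rational cohomology class of $C$ as the pair $(a,b)$ of its values on the two cells. The Chern character of any element of $\widetilde K(C)_{(7)}$ satisfies
\begin{equation}\label{eq:integrality}
a\in\ZZ_{(7)},\qquad b-ea\in\ZZ_{(7)},
\end{equation}
where $e$ represents the complex $e$-invariant of $\nu$. That invariant is injective on the odd torsion of $\pi^s_{11}=\ZZ/504$ \cite{Adams}, so $e\notin\ZZ_{(7)}$.

Suppose the composite is null-homotopic, so that $x$ extends over $P^8\wedge C_\nu$. Consider the cofibre sequence
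$$S^7\wedge C_\nu\longrightarrow P^8\wedge C_\nu\longrightarrow C\stackrel{7}{\longrightarrow}C .$$
Since $\widetilde{KO}(S^7\wedge C_\nu)=0$, the vector bundle underlying the extension is pulled back from some $\zeta\in\widetilde{KO}(C)$. The restriction of $\zeta$ to $S^{20}$ is not divisible by 7, as its pullback to $P^{20}$ is non-zero. So $\mathrm{ch}(\zeta\otimes\CC)=(a,b)$, with $a$ a unit of $\ZZ_{(7)}$. The pullback of $\zeta$ to $P^8\wedge C_\nu$ is topologically trivial, so by exactness $\zeta=7\eta$ in $[C,B\Top]$ for some $\eta$.

Products vanish in the reduced cohomology of $C$. Expanding $\log(u/\tanh u)$, we find that the Hirzebruch classes of $\zeta$ are
$$L_k(\zeta)=\ell_k\,\mathrm{ch}_{2k}(\zeta\otimes\CC),\qquad \ell_k=2^{2k}(2^{2k-1}-1)\frac{B_{2k}}{2k}.$$
Hence $L(\eta)-1=(\mu_5a,\mu_8b)$, where $\mu_k=\ell_k/7$. From $B_{10}=5/66$ and $B_{16}=-3617/510$ we get
\begin{equation}\label{eq:mu}
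\mu_5=\frac{2^8\cdot73}{33}\equiv1,\qquad \mu_8=-\frac{2^{11}\cdot4681\cdot3617}{255}\equiv4\pmod 7 .
\end{equation}

The groups $\pi^s_{19}$ and $\pi^s_{31}$ have no 7-torsion, so $m\eta$ is fibre homotopically trivial for some $m$ prime to 7. By a theorem of Sullivan, an oriented topological bundle has a Thom class in $KO[\frac12]$ whose Pontryagin character is $L^{-1}$ times the ordinary Thom class \cite[Chapter 5]{MM}. Transporting this class along a fibre homotopy trivialization of $m\eta$ shows that $L(\eta)-1$ satisfies (\ref{eq:integrality}). Thus $\mu_8b-e\mu_5a$ lies in $\ZZ_{(7)}$, as does $\mu_8(b-ea)$. Their difference is $(\mu_8-\mu_5)ae$. By (\ref{eq:mu}) this gives $e\in\ZZ_{(7)}$, a contradiction.
\end{proof}

\section{Lifting diffeomorphisms to symplectomorphisms}\label{sec:lifting}

\subsection{The lift to the cosphere bundle}

The cosphere bundle of $\RR^{12}$ is the contact manifold $\RR^{12}\times S^{11}$. A family $\alpha$ of diffeomorphisms of $\RR^{12}$ lifts to a compactly supported family $\widetilde\alpha$ of contactomorphisms. These preserve the coorientation, and act on the spheres by the inverse transpose of the derivative. The next result says that lifting doubles the smoothing class.

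\begin{proposition}\label{prop:double}
Let $\alpha$ be a family of diffeomorphisms of $\RR^{12}$ over $H'$ whose unstable class factors through $\Top(11)/O(11)$. Put $Z=H'\times\RR\times\RR^{12}$. Then there is a compactly supported topological isotopy from the identity to $\widetilde\alpha$, fibrewise over $H'$, whose trace has as its class the pullback of $2\kappa(\alpha)$ along $(Z\times S^{11})^+\to Z^+$.
\end{proposition}

\begin{proof}
Let $k:Z\to Z$ be the trace that defines $\kappa(\alpha)$. Let $\E$ be the bundle of vectors tangent to $\RR^{12}$ over the target of $k$. The unstable class is represented by a fibrewise homeomorphism $\theta:Z\times\RR^{12}\to\E$ covering $k$, which outside a compact subset of $Z$ is the vertical derivative of $k$. By hypothesis, after a compactly supported homotopy we may assume that
$$\E=\E_0\oplus\RR,\qquad\theta=\theta_0\oplus\id,$$
and we may take the splitting to be smooth. Choose a smooth metric on $\E_0$ for which $\theta_0$ is an isometry outside a compact subset of $Z$.

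The sphere bundle $S(\E)$ is the fibrewise one-point compactification of $\E_0$, and the metric identifies it with $S(\E^*)$. So $\theta_0$ extends to a homeomorphism
$$\widetilde k:Z\times S^{11}\longrightarrow S(\E^*)=Z\times S^{11}$$
covering $k$. Outside a compact set this is the lift of $k$ to the cosphere bundle, since an isometry corresponds under the metrics to its inverse transpose. Thus $\widetilde k$ is the trace of an isotopy from the identity to $\widetilde\alpha$.

Extend $\widetilde k$ radially to a fibrewise homeomorphism $Z\times\RR^{12}\to\E$, which is linear outside a compact subset of $Z$. Away from the zero sections this map is $\widetilde k\times\id_{(0,\infty)}$. By (S2) and (S3), $\kappa(\widetilde k)$ is therefore pulled back from $Z^+$, and so can be read off on the open set $Z\times\RR^{11}$. There $\widetilde k=\theta_0$, and (S3) gives $\kappa(k)+[k^*\E_0-\RR^{11},\theta_0]$. Each of the two terms is $\kappa(\alpha)$.
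\end{proof}

\subsection{A twisted embedding}

\begin{proposition}\label{prop:embedding}
There is a map $\nu:S^{23}\to S^{12}$, of stable order divisible by $7$, with the following property. For every open ball $\Delta\subset\RR^{12}$ about the origin there is a contact embedding of $\Delta\times S^{11}$ in the standard $\RR^{23}$ for which the collapse map
$$S^{23}\longrightarrow(\Delta\times S^{11})^+\longrightarrow\Delta^+=S^{12}$$
is homotopic to $\nu$.
\end{proposition}

\begin{proof}
The fibre $\{0\}\times S^{11}$ is Legendrian. By the neighbourhood theorem, every Legendrian embedding of $S^{11}$ in $\RR^{23}$ extends to a contact embedding of $\Delta\times S^{11}$ for small $\Delta$. Dilations of $\RR^{12}$ lift to contactomorphisms, so the size of $\Delta$ does not matter.

A Legendrian immersion determines a complex trivialization of $TS^{11}\otimes\CC$. By the $h$-principle for Legendrian immersions \cite{EM}, every homotopy class of trivializations occurs, and a generic Legendrian immersion is an embedding. Starting from the Legendrian unknot, we can therefore change the trivialization by any element of $\pi_{11}(U(11))=\pi_{11}(U)$.

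Along the sphere, the derivative of the contact embedding is, up to homotopy, the sum of this trivialization and the identity on the line transverse to the contact structure. So the stable framing of $S^{11}$ changes by the image of the chosen element in $\pi_{11}(O)$. Up to sign, the stable class of the collapse map changes by its image under $J:\pi_{11}(O)\to\pi^s_{11}=\ZZ/504$. Now $\pi_{11}(U)\to\pi_{11}(O)$ is an isomorphism away from 2, and $J$ is onto. Hence some choice gives a class of order divisible by 7.
\end{proof}

\subsection{The family of symplectomorphisms}

With $x$ and $\nu$ as above, define
$$y=2\,x\circ(1\wedge\nu)\in\Sm(P^{31}).$$
This group is $\ZZ/7$ by (\ref{eq:H31}), and $y\neq0$ by Proposition \ref{prop:product}.

\begin{theorem}\label{thm:family}
For every pointed map $q:H^+\to P^6$ there is a family $g$ of symplectomorphisms of the standard $\RR^{24}$ over $H$ such that
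$$\kappa(g)=\pm\,y\circ(q\wedge1)\in\Sm(H^+\wedge S^{25}).$$
\end{theorem}

\begin{proof}
By Morlet's theorem there is a family $\alpha$ of diffeomorphisms of $\RR^{12}$ over $H'=H\times\RR$ with unstable class
$$H^+\wedge S^{14}\stackrel{q\wedge1}{\longrightarrow}P^{20}\stackrel{x}{\longrightarrow}\Top(11)/O(11)\longrightarrow\Top(12)/O(12).$$
Use Proposition \ref{prop:embedding} to transplant $\widetilde\alpha$, together with the isotopy of Proposition \ref{prop:double}, into $\RR^{23}$. We obtain a family $c_{w,u}$ of contactomorphisms over $H\times\RR$, and by (S2) its class is $\pm y\circ(q\wedge1)$. We may assume that its support lies in $0<u<1$. Regarding the last parameter as a coordinate gives a family
$$f_w(v,r)=(c_{w,r}(v),r)$$
of diffeomorphisms of $\RR^{23}\times\RR$ over $H$, with the same class up to sign.

If $\lambda$ is the standard contact form, then $(\RR^{23}\times\RR,\d(e^r\lambda))$ is symplectomorphic to an open half-space in $\RR^{24}$. So it suffices to deform $f$ to a family preserving this form. This is a version with parameters of \cite[Proposition 3.1]{CKS}. We give the argument, omitting $w$ from the notation.

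Let $V_u$ generate the loop $c_u$, $0\leq u\leq1$. The lift of this loop to the symplectization is again a loop. It is generated by a field $V_u+b_u(v)\partial_r$, which is Hamiltonian for a function $F_u$ that vanishes when $v$ is large. Choose a cut-off $\chi(r)$ equal to $0$ for $r\leq0$ and to $1$ for $r\geq1$. Let $X^1_u$ be the Hamiltonian field of $\chi F_u$, and let $X^0_u$ generate the isotopy $(v,r)\mapsto(c_{u\chi(r)}(v),r)$.

For $0\le\tau\le1$ the field $(1-\tau)X^0_u+\tau X^1_u$ vanishes for $r\leq0$ and for large $v$. For $r\geq1$ it equals $V_u+\tau b_u\partial_r$. The integral of $b_u$ along each orbit of the loop is zero, so the time-one map is the identity for large $r$, and hence has compact support. These time-one maps form a smooth homotopy of families. At $\tau=1$ they are symplectic. At $\tau=0$ we have $(v,r)\mapsto(c_{\chi(r)}(v),r)$, which is joined to $f$ by interpolating between $\chi(r)$ and $r$.
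\end{proof}

\section{Twisting a Hamiltonian cover}\label{sec:twisting}

We use the local notion of symplectic homeomorphism, as in \cite{BO}.

\begin{definition}
A homeomorphism $h$ between symplectic manifolds is a \emph{symplectic homeomorphism} if every point has a neighbourhood on which $h$ is a uniform limit of smooth symplectic embeddings. A \emph{topological symplectic manifold} is a topological manifold with an atlas of charts in the standard $\RR^{2n}$ whose changes of coordinates are symplectic homeomorphisms.
\end{definition}

By a degree argument, the images of the approximating embeddings eventually contain a fixed neighbourhood of the image point, and their inverses converge there. So $h^{-1}$ is also a symplectic homeomorphism.

\subsection{Two quotients of one cover}

Let $(S,\omega_S)$ be a connected symplectic manifold with a symplectic action of $\RR$. Assume that the Hamiltonian holonomy, which is the group of periods of the closed 1-form dual to the generator, is $\ZZ$. Assume also that the cylinder valued momentum map $\KK:S\to\RR/\ZZ$ is a trivial fibration, with fibre $H$ as in \S\ref{sec:class}. Put
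$$U=S\times\RR^{24},\qquad\omega=\omega_S+\d\lambda_0,$$
where $\lambda_0$ is the radial Liouville form, and let $\RR$ act on the first factor.

The minimal Hamiltonian cover $\widehat U$ has a momentum map $\JJ$ lifting $\KK$, and its deck group is identified with the holonomy \cite[\S\S2--3]{MO}. In our case $\widehat U=H\times\RR\times\RR^{24}$, with
$$\JJ(w,t,z)=t,\qquad T(w,t,z)=(w,t+1,z),$$
where $T$ generates the deck group.

Let $g$ be a family of symplectomorphisms of $\RR^{24}$ over $H$. After rescaling, we may assume each $g_w$ is supported in the open unit ball. For small $\varepsilon>0$ define, using (\ref{eq:alexander}),
$$T'(w,t,z)=(w,t+1,g^\varepsilon_w(z)).$$
Since $\JJ\circ T'=\JJ+1$, the map $T'$ generates a free and proper action. So $U'=\widehat U/\langle T'\rangle$ is a smooth manifold, and it coincides with $U$ outside a compact set.

Fix a smooth function $\rho_1$ on $[-\frac12,\frac12]$ with values in $[0,1]$, which vanishes exactly for $t\leq0$ and equals $1$ near $t=\frac12$. Put $\rho=\varepsilon\rho_1$, and on $\JJ^{-1}[-\frac12,\frac12]$ define
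\begin{equation}\label{eq:Phi}
\Phi(w,t,z)=(w,t,g_w^{\rho(t)}(z)).
\end{equation}
This extends to a homeomorphism of $\widehat U$ with $\Phi T=T'\Phi$, and so descends to a homeomorphism $\Phi:U\to U'$. It is a diffeomorphism away from
$$\Sigma=\{t=0,\ z=0\}\subset U,$$
because (\ref{eq:Phi}) is the identity where $|z|\geq\rho(t)$.

\subsection{The symplectic homeomorphism}

The Alexander trick preserves symplectic maps of a ball, a fact used for example in \cite{Sey}. The map $\Phi$ is nevertheless not symplectic, since it depends on $w$ and $t$. We correct it by Moser's method.

\begin{theorem}\label{thm:twist}
For small $\varepsilon$ there are a smooth symplectic form $\omega'$ on $U'$ and a symplectic homeomorphism $h:(U,\omega)\to(U',\omega')$ such that $\omega'=\omega$ and $h=\id$ outside a compact subset of $\{|t|<\frac12\}$. The class $\kappa(h)$ is the pullback of $\kappa(g)$ along the collapse map $U^+\to H^+\wedge S^{25}$.
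\end{theorem}

In this statement the complements of the compact sets in $U$ and $U'$ are identified by $\Phi$.

\begin{proof}
There is a function $\sigma(w,z)$, compactly supported in $H\times\{|z|<1\}$, with $g_w^*\lambda_0-\lambda_0=\d_z\sigma$. Write $G(w,c,z)=g^c_w(z)$ for $c>0$. The 1-form $G^*\lambda_0-\lambda_0-\d\bigl(c^2\sigma(w,z/c)\bigr)$ has no $\d z$ component, and is homogeneous of degree 2 under scaling of $(c,z)$. It therefore equals
$$c^2A(w,z/c)+c\,a(w,z/c)\,\d c,$$
where $A$ takes values in $T^*_wH$ and $a$ is real. Both are smooth and compactly supported in $H\times\{|z|<1\}$.

Choose a cut-off $\chi(t)$ equal to $1$ for $t\leq\frac14$ and to $0$ near $t=\frac12$. Define
\begin{equation}\label{eq:eta}
\eta=\chi(t)\,\rho\,\bigl(\rho\,A(w,z/\rho)+\rho'\,a(w,z/\rho)\,\d t\bigr)
\end{equation}
for $t>0$, and $\eta=0$ for $t\leq0$. This is a compactly supported 1-form on $U$, smooth away from $\Sigma$. On $\{|t|<\frac14\}\setminus\Sigma$ the map (\ref{eq:Phi}) satisfies
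\begin{equation}\label{eq:pullback}
\Phi^*\omega=\omega+\d\eta .
\end{equation}
Let $\omega'$ be the image of $\omega+\d\eta$ under $\Phi$. By (\ref{eq:pullback}) it equals $\omega$ in the part $|t|<\frac14$ of $U'$, and so it extends smoothly over $\Phi(\Sigma)$.

The function $\rho$ and its first three derivatives are $O(\varepsilon)$, and $|z|\leq\rho$ on the support of $\eta$. So each differentiation of (\ref{eq:eta}) costs at most a factor $C/\rho$. With respect to a fixed metric, on $\{\rho>0\}$ we have
\begin{equation}\label{eq:estimates}
|\eta|\leq C\varepsilon\rho,\qquad|\nabla\eta|\leq C\varepsilon,\qquad|\nabla^2\eta|\leq C\varepsilon/\rho,
\end{equation}
with $C$ independent of $\varepsilon$. For small $\varepsilon$ the forms $\omega_\tau=\omega+\tau\,\d\eta$, $0\leq\tau\leq1$, are therefore uniformly non-degenerate on the support of $\eta$. In particular $\omega'$ is symplectic.

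Define $X_\tau$ by $\mathbf{i}_{X_\tau}\omega_\tau=-\eta$, with $X_\tau=0$ on $\Sigma$. By (\ref{eq:estimates}), $X_\tau=O(\varepsilon\rho)$ and
$$|\nabla X_\tau|\leq C\bigl(|\nabla\eta|+|\eta|+|\nabla^2\eta|\,|\eta|\bigr)=O(\varepsilon).$$
So $X_\tau$ is Lipschitz, has compact support, and is smooth away from $\Sigma$. Its flow $m_\tau$ is an isotopy of homeomorphisms fixing $\Sigma$. On $U\setminus\Sigma$ the flow is smooth, and $m_\tau^*\omega_\tau=\omega$. Put $h=\Phi\circ m_1$. This is a homeomorphism, and a symplectomorphism away from $\Sigma$. By (S1) we have $\kappa(h)=\kappa(\Phi)$. Since (\ref{eq:Phi}) is the trace of an isotopy from the identity to $g^\varepsilon$, (S2) shows that this is the stated class.

It remains to approximate $h$ near $\Sigma$. On the strip $|t|<\frac14$, replace $\rho$ by $\rho+\delta$, where $0<\delta<\varepsilon$, and use (\ref{eq:Phi}) and (\ref{eq:eta}) for all $t$ in the strip. The resulting $\Phi^\delta$, $\eta^\delta$ and $X^\delta_\tau$ are smooth, and (\ref{eq:pullback}) and (\ref{eq:estimates}) still hold. As $\delta\to0$, $\Phi^\delta$ converges uniformly to $\Phi$.

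The fields $X^\delta_\tau$ also converge uniformly to $X_\tau$. Indeed, for any $\delta_0>0$ the forms $\eta^\delta$ converge in $C^1$ where $\rho\geq\delta_0$, and both fields are $O(\delta_0+\delta)$ where $\rho<\delta_0$. For small $\varepsilon$ the time-one map $m^\delta_1$ is defined on $|t|<\frac18$, and by Gronwall's inequality it converges uniformly to $m_1$. So $\Phi^\delta\circ m^\delta_1$ is a smooth symplectic embedding of this smaller strip in $U'$, and it converges uniformly to $h$.
\end{proof}

\subsection{Example}\label{sec:example}

Let $L$ be a closed connected oriented 3-manifold such that $H^2(L;\ZZ)$ has a direct summand $\ZZ/7$. Let $v\in H^2(L;\ZZ/7)$ be the reduction of a generator of this summand, so that $v\neq0$. Put $Q=L\times\RR/\ZZ$, with coordinate $t$ on the circle, and $S=T^*Q$. Let $\RR$ act by adding multiples of $\d t$ to covectors. The holonomy is $\ZZ$ and, with the appropriate sign, $\KK=t$. Since $L$ is parallelizable,
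$$H\cong L\times\RR^4,\qquad U=T^*Q\times\RR^{24}\cong Q\times\RR^{28}.$$
By (\ref{eq:H31}), $\Sm(U^+)_{(7)}\cong H^3(Q;\ZZ/7)$. Write $\lambda$ for the sum of the canonical 1-form and $\lambda_0$.

\begin{corollary}\label{cor:model}
There is a symplectic homeomorphism $h:U\to U'$ as in Theorem \ref{thm:twist} such that the $7$-primary part of $\kappa(h)$ is a non-zero multiple of $v\cup[\d t]$. Moreover $\omega'$ has a primitive $\lambda'$ which equals $\lambda$ outside a compact set.
\end{corollary}

\begin{proof}
In $H^+=L_+\wedge S^4$ the suspension of $v$ is the Bockstein of a class in $H^5(H^+;\ZZ/7)$. The complex $H^+$ has dimension 7 and $P^6\to K(\ZZ/7,5)$ is 7-connected, so this class is induced by a map $q:H^+\to P^6$. Then $q^*$ takes a generator of $H^6(P^6;\ZZ/7)$ to the suspension of $v$. Now apply Theorems \ref{thm:family} and \ref{thm:twist} and the naturality of (\ref{eq:H31}). The last claim holds because $H^2_c(U';\RR)\cong H^2_c(Q\times\RR^{28};\RR)=0$.
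\end{proof}

From now on, $D\cong Q\times D^{28}$ denotes a round disc bundle in $U$ large enough to contain these compact sets in its interior, and $D'=h(D)$. Both are Liouville domains, and they coincide near their boundaries.

\section{Smooth structures on closed topological symplectic manifolds}\label{sec:closed}

\subsection{Failure of uniqueness}

We use two rigidity properties of a closed nilmanifold $N$ of dimension at least 5. By Malcev's theorem, every homotopy self-equivalence of $N$ is homotopic to a diffeomorphism. By \cite[\S15B]{Wall} or \cite{FH}, a homotopy self-equivalence of $N\times[0,1]$ which restricts to a homeomorphism of the boundary is homotopic, relative to the boundary, to a homeomorphism. In particular, homotopic homeomorphisms of $N$ are concordant.

\begin{theorem}\label{thm:unique}
In every even dimension at least $32$ there are closed connected symplectic manifolds $N$ and $N'$ which are related by a symplectic homeomorphism and are not diffeomorphic.
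\end{theorem}

\begin{proof}
Let $L$ be the mapping torus of the automorphism $\left(\begin{smallmatrix}1&7\\0&1\end{smallmatrix}\right)$ of $\RR^2/\ZZ^2$. Then $H^2(L;\ZZ)\cong H_1(L;\ZZ)\cong\ZZ^2\oplus\ZZ/7$, so \S\ref{sec:example} applies. The manifold $Q$ is integral affine, and the differentials of its integral affine functions form a Lagrangian lattice bundle $\Lambda\subset T^*Q$. For large $R$, the domain $D$ embeds symplectically in
$$N=(T^*Q/R\Lambda)\times(\RR^{24}/R\,\ZZ^{24}).$$
This is the mapping torus of a unipotent automorphism of a torus, and hence a nilmanifold. Let $N'$ be the result of replacing $D$ by $D'$, and extend $h$ by the identity to a symplectic homeomorphism $h:N\to N'$.

The class of this extension is non-zero. Indeed, $N$ is parallelizable, so Poincar\'e duality identifies the map $\Sm(D/\partial D)\to\Sm(N_+)$ with the map induced by the inclusion $D\to N$ in the associated homology theory. That map is injective, because $D\to N\to Q$ is a homotopy equivalence.

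Suppose $f:N'\to N$ were a diffeomorphism. Then $fh$ would be homotopic, and so concordant, to a diffeomorphism of $N$. By (S1) we would have $\kappa(h)=\kappa(fh)=0$, a contradiction. For higher dimensions, take products with a symplectic torus and use (S2).
\end{proof}

\subsection{Convex boundaries and caps}

To rule out all smooth structures we use $h$ as a gluing map, and arrange that its class can be absorbed on neither side. Two existence theorems are needed.
\begin{description}
\item[(C1)] In every positive even dimension there is a Liouville domain of the form $Y_0\times[-1,1]$, with $Y_0$ closed and connected. Thus the Liouville field points outwards along both boundary components \cite[Theorem C]{MNW}.
\item[(C2)] Every closed cooriented contact manifold is the concave boundary of a compact symplectic manifold with no other boundary, called a \emph{cap} \cite{CE,Laz}.
\end{description}
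We will have no control over the topology of the cap, so we first attach handles. The next statement is a standard application of Weinstein's contact surgery \cite{Wei}.

\begin{proposition}\label{prop:handles}
Let $(Y,\xi)$ be a closed cooriented contact manifold of dimension $2n-1$. Let $f:X\to Y$ be a map from a finite complex of dimension at most $n-2$, such that the complex bundle $f^*\xi\oplus\CC$ is trivial. Then there is a compact symplectic cobordism $W$, with concave boundary $Y$ and convex boundary $\partial_+W$, in which $f$ is null-homotopic.
\end{proposition}

\begin{proof}
Start with a piece $W=Y\times[0,1]$ of the symplectization. We extend $f$, and a trivialization of $f^*TW$, over the cone on $X$ one cell at a time, attaching one handle to $W$ for each cell. The vertex can be sent anywhere.

The boundary of the next cell gives a map $\varphi:S^k\to W$, with $k\leq n-2$, and a trivialization of $\varphi^*TW$. The handles attached so far have index less than $n$, so by general position we can deform $\varphi$ into $\partial_+W$. There $TW=\xi\oplus\CC$. Write $\CC^n=(TS^k\otimes\CC)\oplus\CC^{n-1-k}\oplus\CC$ over $S^k$, with the last summand spanned by the normal to $S^k\subset\RR^{k+1}$. Since $U(n)/U(n-1)=S^{2n-1}$ is $k$-connected, the trivialization is homotopic to the stabilization of an isomorphism
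$$(TS^k\otimes\CC)\oplus\CC^{n-1-k}\longrightarrow\varphi^*\xi .$$
By the $h$-principle for isotropic immersions and general position \cite{EM}, the map $\varphi$ and this isomorphism are homotopic to an isotropic embedding with a trivialization of its conformal symplectic normal bundle. Attach the corresponding Weinstein handle, which has index $k+1<n$. The map extends over the cell as the core of the handle, and by construction the trivialization extends too.
\end{proof}

\subsection{Failure of existence}

\begin{theorem}\label{thm:exist}
For every $n\geq33$ there is a closed connected topological symplectic manifold of dimension $2n$ whose underlying topological manifold has no smooth structure. In particular, it is not homeomorphic to any symplectic manifold.
\end{theorem}

\begin{proof}
In \S\ref{sec:example} take $L$ to be a lens space with fundamental group $\ZZ/7$, so that its 2-skeleton is $P^2$. Let $V=Y_0\times[-1,1]$ be a Liouville domain of dimension $2n-32$ as in (C1), with Liouville form $\beta$.

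We first construct the manifold. Glue
$$Y_0\times[-1,\tfrac12)\times D\qquad\mbox{and}\qquad Y_0\times(-\tfrac12,1]\times D'$$
by the symplectic homeomorphism $\id\times h$ over $Y_0\times(-\frac12,\frac12)$, and call the result $E$. The gluing map is the identity near $\partial D$. So a neighbourhood of $\partial E$ is a smooth symplectic manifold with corners. On it the forms $\beta+\lambda$ and $\beta+\lambda'$ fit together to give a Liouville form, whose field points outwards along every face. After rounding the corners, $Y=\partial E$ is a smooth convex boundary, with a contact structure $\xi$.

The map $\id\times h$ also gives a homeomorphism
\begin{equation}\label{eq:product}
V\times D\longrightarrow E .
\end{equation}
It identifies $E$ with $Y_0\times Q\times D^{29}$ and $Y$ with $Y_0\times Q\times S^{28}$, where $D^{29}=[-1,1]\times D^{28}$. Fix $y_0\in Y_0$ and put
$$B=P^2\times\RR/\ZZ\subset Q,\qquad X=\{y_0\}\times B\times S^{28}\subset Y .$$
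The complex $X$ has dimension $31\leq n-2$.

We claim that $\xi\oplus\CC$ is trivial on $X$. The complex bundle $TV$ is trivial along $\{y_0\}\times[-1,1]$, and $TD$ is trivial because $Q$ is parallelizable. By Theorem \ref{thm:twist}, this trivializes $\xi\oplus\CC$ on $X$ outside a compact subset of $P^2\times(-\frac12,\frac12)\times\mathrm{int}\,D^{28}$ in the face $\{1\}\times D^{28}$. So the bundle is pulled back from $P^2_+\wedge S^{29}\simeq S^{29}\vee P^{31}$, whose reduced complex $K$-group is zero. It is therefore stably trivial, and it is trivial since its rank exceeds $\dim X$.

By Proposition \ref{prop:handles} there is a symplectic cobordism $W$ from $Y$ in which $X$ is null-homotopic. Let $W'$ be a cap for $\partial_+W$. After the usual rescaling and insertion of pieces of symplectizations, the symplectic forms glue along the collars, and we obtain a closed connected manifold
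$$M=E\cup W\cup W' .$$
It is covered by the interiors of the two pieces of $E$ and a neighbourhood of $W\cup W'$. Each of these three sets is a smooth symplectic manifold, and on the overlaps they are related by the identity or by $\id\times h$. Their Darboux charts make $M$ a topological symplectic manifold.

Now we show that $M$ has no smooth structure. Its stable topological tangent bundle has one vector bundle structure over $E$, coming from (\ref{eq:product}), and another over $W$, coming from the smooth structure of $W$. Over $Y$ they differ by a class $\kappa_Y\in\Sm(Y_+)$. By (S2), the restriction $\kappa_Y|_X$ is the pullback of $\kappa(h)$ along
$$X\longrightarrow B_+\wedge S^{28}\subset Q_+\wedge S^{28}=U^+,$$
where the first map collapses everything outside the face $\{1\}\times D^{28}$.

The class $v\cup[\d t]$ is non-zero on $B$. By Corollary \ref{cor:model} and (\ref{eq:H31}), $\kappa(h)$ is therefore non-zero on $B_+\wedge S^{28}$. The collapse map is injective on $\Sm$, since $B\times\{\mathrm{pt}\}$ is a retract of $X$. So $\kappa_Y|_X$ is non-zero and vanishes on $B\times\{\mathrm{pt}\}$. In particular it is not pulled back along the projection $X\to B$.

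Suppose $M$ had a smooth structure. Comparing its tangent bundle with the two structures above would give classes $d_E\in\Sm(E_+)$ and $d_W\in\Sm(W_+)$ with
$$\kappa_Y=d_E|_Y-d_W|_Y .$$
Here $d_W|_X=0$, because $X$ is null-homotopic in $W$. The class $d_E|_X$ is pulled back from $B$, because $X$ lies in $\{y_0\}\times B\times D^{29}\subset E$. Then $\kappa_Y|_X$ would be pulled back from $B$, which is a contradiction.
\end{proof}

\end{document}
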